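\documentclass[10pt]{article}
\usepackage{latexsym,amsmath,amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\pf}{\noindent\textit{Proof:} }
\newcommand{\fin}{\hfill$\Box$\medskip}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\cyc}{\mathrm{cyc}}

\begin{document}

\title{Anabelian subvarieties of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Keywords}: \'Etale homotopy type, anabelian geometry, $p$-adic Hodge theory, period maps.

\textbf{MSC}: 14F35, 14G35, 14G45

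\begin{abstract}
We prove that a general complete intersection of large degree in a Shimura variety is determined, among all smooth projective varieties, by its \'etale homotopy type with its Galois action. The base field may be finitely generated or $p$-adic. These varieties all have the arithmetic fundamental group of the ambient variety, so the information lies in the higher homotopy.

The result comes from a general theorem: under a transversality condition, a Galois equivariant map of homotopy types preserves the germs of the period map of a de Rham local system. The proof makes no reduction to curves or to abelian varieties.
\end{abstract}

\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

This article is concerned with the reconstruction of a variety from its homotopy type. In \cite[\S 3.5]{To}, B. To\"en attaches Hodge, crystalline and $l$-adic homotopy types to an algebraic variety. He raises the Torelli problem for the first. He suggests that the Galois action on the last should extend anabelian geometry beyond $K(\pi,1)$ varieties, and he names hyperplane sections of a $K(\pi,1)$ as a case to try. We obtain three results in this direction.

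\begin{itemize}
\item General hypersurface sections and complete intersections of large degree in Shimura varieties are anabelian.
\item For a larger class of varieties, which contains all smooth projective subvarieties of Shimura varieties uniformized by the ball, nondegenerate maps of homotopy types preserve the germs of period maps.
\item When these germs separate points, such a map of homotopy types determines a morphism of varieties.
\end{itemize}

\begin{center}\textit{Complete intersections in Shimura varieties}\end{center}

We write $X_{\et}$ for the profinite \'etale homotopy type of a variety $X$ over a field $k$. It comes with a map to the classifying space $BG_k$ of the absolute Galois group. Maps and equivalences \emph{over $k$} are taken over $BG_k$.

Let $M$ be a connected Shimura variety of neat level, attached to a $\Q$-simple adjoint group and defined over a number field $k_0$. Fix a projective embedding of its Baily--Borel compactification and an integer $n$ with $2\le n<\dim M$. If $M$ is not compact, assume that $n$ is smaller than the codimension of the boundary.

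\begin{thm}{(See Thm.~\ref{shimura})}\label{A}
For every multidegree whose entries are large enough, there is a dense Zariski open set $\mathcal U$ of $n$-dimensional complete intersections in $M$ with the following property. Let $k\supset k_0$ be finitely generated, or finite over some $\Q_p$. Let $X\in\mathcal U(k)$, and let $Y$ be any smooth projective variety over $k$. If $Y_{\et}$ and $X_{\et}$ are equivalent over $k$, then $Y$ and $X$ are isomorphic over $k$.
\end{thm}

The varieties in $\mathcal U$ are mutually diffeomorphic, and their arithmetic fundamental group is that of $M_k$. Both the higher homotopy and the Galois action are therefore needed. Shimura varieties of exceptional type are included.

\begin{center}\textit{Homotopy types and local periods}\end{center}

Let $K$ be a finite extension of $\Q_p$. A de Rham local system $\rho$ on a variety $X$ over $K$ gives a filtered connection $E_X$, with a Kodaira--Spencer map and a Griffiths line bundle $\omega_X$. We call $\rho$ \emph{transverse} if the Kodaira--Spencer map is injective and satisfies a dimension inequality with respect to the Springer map (Def.~\ref{transverse}). This holds on Shimura varieties, and it passes to general hyperplane sections.

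Let $X$ and $Y$ be smooth projective of dimension $n$. We call a map $f:Y_{\et}\to X_{\et}$ over $K$ \emph{nondegenerate} if $f^*\rho$ is de Rham, has the same Hodge type as $\rho$, and satisfies $(\omega_Y^n)\neq0$.

\begin{thm}{(See Thm.~\ref{main})}\label{B}
If $\rho$ is transverse and $f$ is nondegenerate, then the formal germ of $(Y,E_Y)$ at the generic point is isomorphic to the formal germ of $(X,E_X)$ at some geometric point.
\end{thm}

\begin{thm}{(See Thm.~\ref{hom})}\label{C}
Suppose also that distinct geometric points of $X$ have non-isomorphic germs. Then there is a unique surjective morphism $\varphi:Y\to X$ such that $\varphi^*E_X$ and $E_Y$ are formally isomorphic at the generic point. If $f$ is induced by a morphism, this morphism is $\varphi$.
\end{thm}

\begin{center}\textit{The twisted tower}\end{center}

We restrict $f$ to a divisorial point $\operatorname{Spec}L$ of $Y$, chosen so that its Hodge--Tate flag is as transcendental as possible. Over $X_L$ we form the tower $\widetilde X$ of isomorphisms between $\rho$ and the fibre of $f^*\rho$ at $L$. The map $f$ shows that the cohomology of $L$ injects into that of $\widetilde X$. In particular a certain class of degree $n+1$, with coefficients in a truncation of $\bB_{dR}^+$, survives on $\widetilde X$.

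The proof then has three steps. First, the local cohomological dimension of $\widetilde X$ is bounded by the dimension of the intersection of two Lie algebras of Sen operators. Second, transversality shows that large intersections occur on small subsets, so that the class survives on one affinoid. This gives a bounded invariant functional on a period ring. Third, the entries of the period matrix which fail to respect the Hodge filtrations have negative weight, and boundedness makes them nilpotent modulo the kernel of the functional. The quotient provides a point of $X$ with values in a differential field, together with the required isomorphism.

\begin{center}\textit{Relations with other works}\end{center}

Hyperbolic curves over sub-$p$-adic fields are anabelian by S. Mochizuki \cite{Mo}. The idea of testing a map on a complete field with imperfect residue field, and of applying $p$-adic Hodge theory there, is his. The closest results in higher dimension that I know rest on the case of curves. Hyperbolic polycurves were treated by Y. Hoshi \cite{Ho} up to dimension four, and by M. Carlson \cite{Ca} in general. A. Schmidt and J. Stix \cite{SS} treated subvarieties of products of hyperbolic curves by means of \'etale homotopy types. They construct a retraction from homotopy equivalences to isomorphisms, and Theorem~\ref{C} has the same form. Y. Ihara and H. Nakamura \cite{IN} showed that Siegel and Hilbert modular varieties themselves fail a natural test for being anabelian. A complex analytic analogue of Mochizuki's theorem is studied by Q. Wang \cite{Wa}.

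Section 2 is an integral form of the geometric Sen theory of L. Pan \cite{Pa} and J. E. Rodr\'{\i}guez Camargo \cite{RC}, whose results concern locally analytic vectors. Expanding around finite level approximations of a period matrix is a method of L. Berger and P. Colmez \cite{BC}. Related pointwise results are due to T. He \cite{He}. Our trace estimates follow J. Tate \cite{Ta} and S. Sen \cite{Se}. The splitting of covers over small discs goes back to W. L\"utkebohmert \cite{Lu}.

\bigskip
\noindent\textsf{Notations and conventions:}
The field $K$ is a finite extension of $\Q_p$, and $|p|=p^{-1}$. Varieties are smooth and geometrically connected, of positive dimension. The norm of a reduced affinoid or perfectoid algebra $B$ is the spectral norm, and $B^+$ is its unit ball. The cyclotomic character is $\chi$, and $t$ is Fontaine's period. We put $\bA_q=\bA_{\inf}/(\ker\theta)^q$ and $\bB_q=\bA_q[1/p]=\bB^+_{dR}/t^q$.

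For a valued field $F\supset\Q_p$, we write $d(F)$ for the transcendence degree of its residue field over $\mathbb F_p$. It is unchanged by completion and by algebraic extension, and $d(F')\le d(F)+\operatorname{tr.deg}(F'/F)$.

The integer $j$ always refers to reduction modulo $p^j$. In \S\S 2--3, the letters $k,l,m$ denote levels in towers, and the constants $c,C$ do not depend on $j$ or on these levels. Their value may change from one line to the next.

\section{Reminders on de Rham local systems}

In this section we collect the results of $p$-adic Hodge theory that we need, and we define transversality.

Throughout, $\bG$ is a connected reductive group over $\Q_p$, and $V$ is a faithful representation of dimension $N$. A \emph{local system} on $X$ is a continuous homomorphism $\rho:\pi_1(X)\to\bG(\Q_p)$. We denote its image by $G$, and we choose a basis of $V$ such that $G\subset GL_N(\Z_p)$.

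\subsection{Filtered connections}

Suppose that $\rho$ is de Rham. Then $D_{dR}$ gives an exact tensor functor $V'\mapsto E(V')$ from representations of $\bG$ to filtered connections on $X$ satisfying Griffiths transversality. It commutes with pullback (\cite[Thm.~3.9]{LZ}, \cite[Thm.~1.1]{DLLZ}). We put
$$E=E(V),\qquad H=\bigoplus_aH^a=\operatorname{gr}E,\qquad \g=\bigoplus_a\g^a=\operatorname{gr}E(\operatorname{Lie}\bG)\subset\operatorname{End}H .$$
The grading defines a geometric conjugacy class of cocharacters of $\bG$, the \emph{type} of $\rho$. The connection induces the Kodaira--Spencer map $\kappa:T_X\to\g^{-1}$. We also put
$$\n_x=\bigoplus_{a<0}\g_x^a,\qquad \omega=\bigotimes_{0\neq F^aE\neq E}\det F^aE .$$
Thus $\omega$ is the last nonzero step of the filtration of $E(V_\omega)$, where $V_\omega=\bigotimes_a\Lambda^{\operatorname{rk}F^aE}V$, with the same range of indices.

\begin{thm}{(Scholze, \cite[Thm.~5.1 and 8.4]{Sc})}\label{scholze}
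\begin{enumerate}
\item If $X'$ is smooth and proper over a complete algebraically closed field $\Omega\supset K$, then $H^i(X',\mathbb F_p)\otimes\cO_\Omega/p\to H^i(X',\cO^+/p)$ is an almost isomorphism.
\item If $X$ is proper and $\rho$ is de Rham, then $H^i(X_{\overline K},V')$ is a de Rham representation. Its filtered module is $H^i_{dR}(X,E(V'))$, and the Hodge--de Rham spectral sequence degenerates.
\end{enumerate}
\end{thm}

\begin{thm}{(Petrov, \cite[Thm.~1]{Pe})}\label{petrov}
A geometrically irreducible $\overline\Q_p$-local system on a smooth variety over $K$ becomes de Rham after a twist by a character of $G_K$.
\end{thm}

\begin{lem}\label{bott}
If $X$ is projective of dimension $n$ and $(\omega^n)\neq0$, then $\kappa$ is generically injective.
\end{lem}

\pf Let $\mathcal N\subset\Omega^1_X$ be the image of the transpose of $\kappa$. Each $F^aE$ has a connection with values in $\Omega^1_X/\mathcal N$, so $c_1(\omega)$ comes from $H^1(X,\mathcal N)$. If $\mathcal N$ has rank less than $n$, then $\mathcal N^{\otimes n}\to\Omega^n_X$ is zero, and $c_1(\omega)^n=0$. \fin

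\subsection{Period matrices}\label{permat}

A \emph{chart} is an affinoid $U\subset X^{ad}$ with a map $(T_1,\dots,T_n)$ to the unit torus which is a composite of rational embeddings and finite \'etale maps. We also require $U$ to lie in an affine open set on which $E$ has a basis $(e_\alpha)$ adapted to the filtration. We write $a_\alpha$ for the degree of $e_\alpha$.

Let $K_\infty=K(\mu_{p^\infty})$. Adjoining $K_\infty$ and all the $T_i^{1/p^k}$ gives an affinoid perfectoid cover of $U$, the \emph{toric tower}. If $\operatorname{Spa}B$ is affinoid perfectoid and pro-\'etale over it, then by \cite[\S 6]{Sc}
$$(\operatorname{Fil}^0\cO\bB_{dR}/t^q)(B)=\bB_q(B)[W_1,\dots,W_n],\qquad W_i=t^{-1}\log(T_i/[T_i^\flat]).$$
This is an algebra over $\cO(U)$, and $\partial/\partial W_i$ acts on $\cO(U)$ as $t\,T_i\partial/\partial T_i$. The geometric Galois group $\Z_p(1)^n$ of the toric tower acts on $W$ by the translations $W\mapsto W-v$, for $v\in\Z_p^n$. The cyclotomic group acts on $W$ by $\chi^{-1}$.

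If $\rho$ is trivialized over $B$, the comparison isomorphism sends the elements $t^{-a_\alpha}e_\alpha$ to a basis of $V\otimes\bB_q(B)[W]$. Let $\widetilde P$ be its matrix, and let $P\in GL_N(B)$ be the value of $\widetilde P$ at $t=W=0$. The isomorphism $P:H\otimes B\simeq V\otimes B$ extends to an isomorphism of tensor functors. The \emph{Hodge--Tate flag} of $V\otimes B$ is formed by the $P(\bigoplus_{a\le i}H^a)$, and it does not depend on the chart.

\subsection{Transversality and local periods}

\begin{df}\label{transverse}
\emph{Let $\mathfrak S_X$ be the variety of triples $(x,v,\n)$, where $x\in X$, $v\in T_xX$ is nonzero, and $\n\subset\g_x$ is a conjugate of $\n_x$ which contains $\kappa(v)$. A de Rham local system is \emph{transverse} if $\kappa$ is injective at every point and $\dim\mathfrak S_X\le2\dim X$.}
\end{df}

The triples with $\n=\n_x$ already form a variety of dimension $2\dim X$. Examples are given in Lemma~\ref{examples}.

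\begin{df}\label{local}
\emph{Let $X$ and $Y$ carry de Rham local systems, and let $\Omega\supset K$ be algebraically closed. Two points $x\in X(\Omega)$ and $y\in Y(\Omega)$ \emph{have the same local periods} if there is an isomorphism between the formal completions of $Y_\Omega$ at $y$ and of $X_\Omega$ at $x$, under which $E_Y$ and $E_X$ become isomorphic filtered connections. We say that \emph{periods separate the points} of $X$ if two distinct geometric points never have the same local periods.}
\end{df}

\section{The twisted tower}

In this section we construct the tower $\widetilde X$ and study it locally. The two results used later are Proposition~\ref{vanish}, on cohomological dimension, and Proposition~\ref{weights}, on weights. Both depend on the approximation of a period matrix at the optimal rate.

In this section and the next, $X$ and $Y$ are projective of dimension $n$, the local system $\rho$ on $X$ is transverse, and $f:Y_{\et}\to X_{\et}$ is nondegenerate. We equip $Y$ with $f^*\rho$. The conclusion of Theorem~\ref{main} is insensitive to a finite extension of $K$, so we assume $\mu_{2p}\subset K$. Then $\Gamma^{\cyc}=\operatorname{Gal}(K_\infty/K)$ is isomorphic to $\Z_p$. We let $K_k$ be the subextension of degree $p^k$.

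\subsection{A point of $Y$}

\begin{lem}\label{eta}
There is a valuation $\eta$ on $K(Y)$ with $d(K(Y))=n$, such that the coordinates of the Hodge--Tate flag at $\eta$ generate a field $F_\eta$ with $d(F_\eta)=n$.
\end{lem}

\pf Let $\widetilde Y\to Y_{\C_p}$ be the $G$-torsor given by $f^*\rho$. The last quotient of the Hodge--Tate flag of $V_\omega$ defines a map from $\widetilde Y$ to a projective space. It pulls $\cO(1)$ back to $\omega_Y\otimes\widehat\cO$. Compose it with specialization to the projective space over $\mathbb F_p$.

Suppose that every point of the image has a closure of dimension less than $n$. The constructible topology of $\widetilde Y$ is compact, so the image lies in a closed subset of dimension less than $n$. Choose $n$ forms over $\Z_p$, of a common degree $b$, with no common zero on this subset. They give a cover of $\widetilde Y$ by $n$ open sets on which $\omega_Y^b\otimes\widehat\cO$ is trivial. By the Kummer sequence for $\widehat\cO^\times$, the class $b\,c_1(\omega_Y)$ modulo a prime $\ell$ vanishes on each of them. Hence its $n$-th power vanishes on $\widetilde Y$. If $\ell$ does not divide the pro-order of $G$, it also vanishes on $Y_{\C_p}$. So almost every prime divides $b^n(\omega_Y^n)$, which is absurd.

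Some point of $\widetilde Y$ therefore has a flag with $d\ge n$. Let $\eta$ be its image in $Y^{ad}$. The inequality $d\le\operatorname{tr.deg}$ shows that $\eta$ is a valuation on $K(Y)$ and gives the two equalities. \fin

Let $L$ be the completion of $K(Y)$ at $\eta$. Choose $T_1,\dots,T_n\in K(Y)$ with algebraically independent residues. Then $L$ is a finite extension of the completion $L_0$ of $K(T)$ for the Gauss norm. The inverse image in $Y$ of a suitable rational subset $\{|h|=1\}$ of the unit torus is finite \'etale over it. This gives a chart $S\subset Y^{ad}$ which contains $\eta$. By Lemma~\ref{bott}, $\kappa_Y$ is injective at $\eta$.

\subsection{The tower and its charts}\label{charts}

On $Y\times X$ there are two $G$-torsors, given by $f^*\rho$ and by $\rho$. The isomorphisms between their reductions modulo $p^m$ form a finite \'etale cover of $Y\times X$. Let $X_m$ be its restriction to $X_L$.

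\begin{df}
\emph{The \emph{twisted tower} is the object $\widetilde X=\varprojlim X_m$ of the pro-\'etale site of $X_L^{ad}$.}
\end{df}

Let $U\subset X^{ad}$ be a chart, with coordinates $T_{n+1},\dots,T_{2n}$. Put $A=\cO(S\times U)$, and let $A_m$ be the ring of the cover of level $m$. The toric tower of $S\times U$ has group
$$\Gamma=\Z_p(1)^{2n}\rtimes\Gamma^{\cyc}.$$
Let $\Gamma_U=\Z_p(1)^n$ be the normal subgroup belonging to $U$, and put $\Gamma_S=\Gamma/\Gamma_U$. Let $\gamma_0,\dots,\gamma_{2n}$ be the standard topological generators of $\Gamma$. The $\gamma_i^{p^k}$ generate an open normal subgroup $\Gamma_k$.

For a rational subset $U'\subset U_L$ we put
$$B_k=\cO(U')\otimes_AA_k[T^{1/p^k}]\otimes_KK_k,\qquad B=\Big(\bigcup_kB_k\Big)^{\wedge}.$$
Then $\operatorname{Spa}B$ is affinoid perfectoid, and it is a $\Gamma$-torsor over the part $\widetilde U'$ of $\widetilde X$ above $U'$. The group $\Gamma_k$ acts trivially on $B_k$.

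Write $W$ and $W'$ for the variables of \S\ref{permat} belonging to $S$ and to $U$. The matrix $\tilde g=\widetilde P_X^{-1}\widetilde P_Y$ is defined on the $G\times G$-torsor. It is invariant under the diagonal subgroup, so it descends to the twisted tower:
$$\tilde g\in GL_N(\bB_q(B)[W,W']).$$
The matrix $g_{\beta\alpha}=t^{a_\alpha-a_\beta}\tilde g_{\beta\alpha}$ is that of an invariant horizontal isomorphism from $E_Y\otimes\cO\bB_{dR}$ to $E_X\otimes\cO\bB_{dR}$. Hence
\begin{equation}\label{equiv}
\gamma(\tilde g_{\beta\alpha})=\chi(\gamma)^{a_\beta-a_\alpha}\,\tilde g_{\beta\alpha}\qquad(\gamma\in\Gamma),
\end{equation}
\begin{equation}\label{horiz}
\partial\tilde g/\partial W_i=\tilde g\,\Theta_i,\qquad\partial\tilde g/\partial W'_i=-\Theta'_i\,\tilde g .
\end{equation}
Here $\Theta_i$ and $\Theta'_i$ are the matrices of $t\nabla$ in the bases $t^{-a_\alpha}e_\alpha$. Their entries lie in $\cO(S)[t]$ and $\cO(U)[t]$. Modulo $t$ they are the components of $\kappa_Y$ and $\kappa_X$.

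Let $z=P_X^{-1}P_Y\in GL_N(B)$. By (\ref{horiz}),
\begin{equation}\label{modt}
\tilde g\equiv\exp(-\kappa_X(W'))\;z\;\exp(\kappa_Y(W))\pmod t .
\end{equation}
By (\ref{equiv}), the element $(v,v')$ of $\Z_p(1)^{2n}$ sends $z$ to $\exp(-\kappa_X(v'))\,z\exp(\kappa_Y(v))$, and $\Gamma^{\cyc}$ multiplies $z_{\beta\alpha}$ by $\chi^{a_\beta-a_\alpha}$. Thus $\gamma(z)=\mathsf R(\gamma)z$, where $\mathsf R$ comes from an $A$-linear algebraic action of $\mathbb G_a^{2n}\rtimes\mathbb G_m$ on matrices. We rescale the $e_\alpha$ by powers of $p$ so that $\kappa_X/p^2$ and $\kappa_Y/p^2$ are integral. Then $\mathsf R(\gamma)$ is integral.

Let $\mu$ denote the grading operator. At a point of $\operatorname{Spa}B$, the \emph{stabilizer} of $z$ is the space of $(v,v',s)$, with coefficients in the completed residue field, such that
\begin{equation}\label{stab}
(s\mu-\kappa_X(v'))\,z=z\,(s\mu-\kappa_Y(v)).
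\end{equation}
It is the kernel of the derivative of the action at $z$. The stabilizer for the subgroup $\Gamma_U$ is zero, since $\kappa_X$ is injective.

\subsection{Approximation at finite level}

\begin{prop}\label{approx}
There are a constant $c$ and matrices $z_k$ with entries in $A_k[T^{1/p^k}]\otimes_KK_k$ such that $|z-z_k|\le p^{c-k}$ for all $k$.
\end{prop}

\pf We work over $S\times U$. The point is to bound Tate's normalized traces uniformly in the level. By a \emph{disc of radius $r$} we mean the lift, through a given geometric point of $S\times U$, of a disc $T_i\mapsto T_i(1+s)$, $|s|\le r$, on which the other coordinates are constant.

\begin{lem}\label{disc}
There is a constant $c$ such that $A_m$ splits over every disc of radius $|p|^{m+c}$.
\end{lem}

\pf View $G\times G$ as a group of matrices over $\Z_p$. The derivations $\partial/\partial T_i$ are bounded on the cover which trivializes the $G\times G$-torsor modulo $p^4$. By Taylor's formula, discs of some fixed radius $r_0$ exist and split this cover. Fix one of them, and let $D_m$ be its subdisc of radius $r_0|p|^{m-2}$.

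We claim that for $m\ge4$ the monodromy $g$ over $D_m$ is trivial modulo $p^m$, and that each entry of $(g-1)/p^m$ modulo $p^3$ is the Kummer character of a unit $u$ with $u(0)=1$ and $|u-1|\le|p|^2$.

On a closed disc over an algebraically closed field, every character is the Kummer character of a unit $u$ with $u(0)=1$. Such a unit satisfies $|u-1|\le1$, and shrinking the radius by a factor shrinks $|u-1|$ by at least the same factor. This proves the claim for $m=4$.

Assume it for $m$. Modulo $p^4$, an entry of $(g-1)/p^m$ is still a character. It is the Kummer character of $uw^{p^3}$, for a unit $w$ with $w(0)=1$. On $D_{m+1}$ we have $|u-1|\le|p|^3$ and $|w-1|\le|p|$. So $u=v^p$ with $v(0)=1$ and $|v-1|\le|p|^2$, and $uw^{p^3}=(vw^{p^2})^p$. Hence the entry is divisible by $p$. Its quotient by $p$ is the character of $vw^{p^2}$ modulo $p^3$, and $|vw^{p^2}-1|\le|p|^2$. \fin

\begin{lem}\label{traces}
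There are constants $c$ and $C$ with the following properties.
\begin{enumerate}
\item For $l\ge m+c$, the normalized trace in the variable $T_i$, from $A_m[T^{1/p^\infty}]\otimes_KK_\infty$ down to the level $T_i^{1/p^l}$, has norm at most $C$.
\item For $k\ge m$ and $l\ge k+c$, the normalized trace from $A_m[T^{1/p^k}]\otimes_KK_\infty$ to $A_m[T^{1/p^k}]\otimes_KK_l$ has norm at most $C$.
\end{enumerate}
\end{lem}

\pf (1) Let $k=m+c$, with $c$ as in Lemma~\ref{disc}, and let $l\ge k+2$. Put $\sigma=T_i^{1/p^l}$ and $r_l=|p|^{p^{k-l}}$. The disc $\sigma\mapsto\sigma(1+s)$, $|s|\le r_l$, maps into a disc of radius $|p|^k$, over which $A_m$ splits. By Cauchy's inequality, $\partial=\sigma\,\partial/\partial\sigma$ has norm at most $r_l^{-1}$ on the ring of level $l$. On the ring of level $l-1$ its norm is at most $|p|\,r_{l-1}^{-1}<1$.

Write an element of level $l$ as $b=\sum_{a=0}^{p-1}b_a\sigma^a$, with $b_a$ of level $l-1$. Then $\partial^eb$ differs from $\sum_aa^eb_a\sigma^a$ by less than $\max_a|b_a|$. The Vandermonde matrix $(a^e)_{0\le a,e<p}$ is invertible over $\Z_p$. Hence
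$$|b_0|\le\max_{e<p}|\partial^eb|\le r_l^{1-p}|b|.$$
The product of the $r_l^{1-p}$ over $l\ge k+2$ is at most $p$.

(2) Norms on finite \'etale $A$-algebras are attained above the finitely many Shilov points of $A$. Embed the residue field of such a point in a complete discretely valued field $F$ with algebraically closed residue field, and let $e$ be its absolute ramification index. The torsor under $G\times G\times\Gamma$ defines a $p$-adic Lie extension of $F$. Its $k$-th layer $F^{(k)}$ splits $A_m[T^{1/p^k}]$. It suffices to bound the normalized traces on $F^{(k)}\otimes_KK_\infty$.

By Sen's theorem \cite{Se}, the upper ramification breaks of $F^{(k)}/F$ are at most $ek+c$. The integral formula for the different gives
$$v_p(\mathfrak D_{F^{(k)}K_l/FK_l})\le\frac1e\int_{-1}^{ek+c}\frac{du}{|\operatorname{Gal}(FK_l/F)^u|}\le Cp^{k-l}.$$
By \cite[\S 3.1]{Ta}, the different of $FK_{l+1}/FK_l$ has valuation $1+O(p^{-l})$. So for $l\ge k+c$ the extension $F^{(k)}K_{l+1}/F^{(k)}K_l$ has degree $p$, and its different has valuation at least $1-Cp^{k-l}$. A uniformizer of $F^{(k)}K_l$ has valuation $O(p^{-l})$. Hence the normalized trace of this extension has norm at most $p^{Cp^{k-l}}$. The product over $l$ is bounded. \fin

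We return to the proposition. The group $G\times G$ acts on $P_X$ and $P_Y$ by matrix multiplication, and $\Gamma$ acts through $\mathsf R$. So the subgroup of level $m$ of $G\times G\times\Gamma$ moves an entry $b$ of $z$ by at most $Cp^{-m}$. By almost purity \cite[Lem.~4.10]{Sc}, $b$ is within $Cp^{-m}$ of an element $b'$ of $A_m[T^{1/p^\infty}]\otimes_KK_\infty$.

Let $\tau_l$, for $l\ge l_0$, be one of the families of traces of Lemma~\ref{traces}, and let $\gamma=\gamma_i^{p^{l_0}}$ be the corresponding generator. Since $\tau_l$ is $p^{-1}$ times a trace of degree $p$ applied to $\tau_{l+1}$, we have
$$|\tau_{l+1}b'-\tau_lb'|\le p\,|(\gamma^{p^{l-l_0}}-1)\tau_{l+1}b'|\le pC\,|\gamma b'-b'|.$$
So $|b'-\tau_{l_0}b'|\le Cp^{-m}$. We apply this to each of the $2n$ variables, and then to the cyclotomic direction. The result is an element of level $m+c$ within $Cp^{-m}$ of $b$. \fin

\subsection{Local cohomological dimension}

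Fix $c$ in Proposition~\ref{approx}, large enough for $p^cz$ to be integral, and put $u=p^{c-k}(z-z_k)$. The entries of $u$ lie in $B^+$, and
$$\gamma(u)=\mathsf R(\gamma)u+p^{c-k}\big(\mathsf R(\gamma)z_k-\gamma(z_k)\big).$$
The last term has entries in $B_k^+$. The same formula therefore defines an action of $\Gamma$ on the polynomial ring $B_k^+[\mathbf u]$ in $N^2$ indeterminates, and the evaluation $\mathbf u\mapsto u$ is equivariant. Modulo $p^j$, and for $k$ large compared with $j$, the element $h_i=\gamma_i^{p^k}$ acts by the translation
\begin{equation}\label{transl}
\mathbf u\mapsto\mathbf u+J_i,\qquad J_i=p^c\,d\mathsf R(\log\gamma_i)\,z_k .
\end{equation}
For a $B_k^+$-module $\mathcal M$, let $\mathcal M_a$ be the module of polynomials in $\mathbf u$ of degree at most $a$ with coefficients in $\mathcal M$.

\begin{lem}\label{koszul}
Let $\Gamma'$ be $\Gamma$ or $\Gamma_U$, and put $\Gamma'_k=\Gamma'\cap\Gamma_k$. Suppose that the stabilizer of $z$ for $\Gamma'$ has dimension at most $r$ at every point of $\operatorname{Spa}B$. Then there are constants $a$ and $c$ such that the following holds for all $j$, all large enough $k$, and every $B_k^+/p^j$-module $\mathcal M$ with a semilinear action of $\Gamma'/\Gamma'_k$.
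\begin{enumerate}
\item For $i>r$, the map $H^i(\Gamma',\mathcal M)\to H^i(\Gamma',\mathcal M_a)$ is killed by $p^c$.
\item If $r=0$, every element of $p^c\mathcal M^{\Gamma'}$ is the trace of an element of $\mathcal M_a^{\Gamma'_k}$.
\end{enumerate}
\end{lem}

\pf We first treat $\Gamma'_k$. Let $a$ be given. For $k$ large compared with $j$ and $a$, the cohomology $H^*(\Gamma'_k,\mathcal M_a)$ is computed by the Koszul complex of the commuting operators $\delta_i=h_i-1$. Indeed, the semidirect product only contributes factors $(h_i^{x}-1)/(h_i-1)$ with $x\equiv1\bmod p^k$, and these act as the identity on $\mathcal M_a$.

Put $s=\dim\Gamma'-r$. We may assume $s>0$. Let $\Delta$ be a minor of size $s$ of the matrix $(J_i)$, using the columns in a set $I$. Cramer's rule gives linear forms $\ell_i$ in $\mathbf u$, for $i\in I$, such that $\ell_i(J_i)=\Delta$ and $\ell_i(J_{i'})=0$ for the other $i'\in I$. Put $\epsilon_i=\ell_ih_i^{-1}$. Then $[\delta_i,\epsilon_i]=\Delta$, and $\delta_{i'}$ commutes with $\epsilon_i$ for $i'\neq i$ in $I$.

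The operator $\mathsf E=\sum_{i\in I}\epsilon_i\delta_i$ preserves $\mathcal M_a$, and $\delta_i\mathsf E=(\mathsf E+\Delta)\delta_i$. Since $\delta_i$ lowers the degree, induction on $a$ gives
$$\prod_{b=0}^a(\mathsf E-b\Delta)=0\quad\text{on }\mathcal M_a .$$
Let $d$ be the differential of the Koszul complex of the $\delta_i$ with $i\in I$, and let $\iota$ be contraction with $(\epsilon_i)$. In degree $e$ we have $d\iota+\iota d=\mathsf E+e\Delta$. So for a cocycle $x$ of degree $e>0$ with values in $\mathcal M_a$, the element $e(e+1)\cdots(e+a)\Delta^{a+1}x$ is a coboundary in $\mathcal M_{a+1}$.

Now add the other $r$ operators. In the spectral sequence of the resulting double complex, every term of total degree $b>r$ has $1\le e\le s$. Composing $s$ inclusions, we find that
\begin{equation}\label{null}
H^b(\Gamma'_k,\mathcal M_a)\longrightarrow H^b(\Gamma'_k,\mathcal M_{a+s})\qquad(b>r)
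\end{equation}
is killed by a fixed nonzero integer times a fixed power of $\Delta$. By hypothesis, the minors formed with $z$ in place of $z_k$ generate an ideal of $B^+$ containing a fixed power of $p$. For large $k$, the minors $\Delta$ therefore generate an ideal of $B_k^+/p^j$ containing the same power. As (\ref{null}) is $B_k^+$-linear, it is killed by a power of $p$ depending only on $a$.

Finally, $\Gamma'$ has finite cohomological dimension, so we have Tate's spectral sequence \cite[\S II.5]{NSW}
$$H_e(\Gamma'/\Gamma'_k,H^b(\Gamma'_k,-))\Longrightarrow H^{b-e}(\Gamma',-).$$
Only terms with $b>r$ contribute to $H^i$ for $i>r$. Composing $\dim\Gamma'$ maps of the form (\ref{null}) gives (1). In degree $0$ the first step of the filtration is the image of the trace, and the other graded pieces have $b>0$. This gives (2). \fin

\begin{prop}\label{vanish}
Under the hypothesis of Lemma~\ref{koszul} there is a constant $c$ such that $p^cH^i(\Gamma',\mathcal M)=0$ for all $i>r$, all $j$, and every $B^+/p^j$-module $\mathcal M$ with a discrete semilinear action of $\Gamma'$. In particular $H^i(\Gamma_U,B)=0$ for $i>0$.
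\end{prop}

\pf A class comes from $\mathcal M^{\Gamma'_k}$ for all large $k$. The inclusion of this module in $\mathcal M$ factors through $(\mathcal M^{\Gamma'_k})_a$, by evaluation at $u$. So Lemma~\ref{koszul} applies. The last assertion follows by passing to the limit in $j$. \fin

\subsection{Weights of bounded functionals}

An element $b$ of a $\Gamma^{\cyc}$-module \emph{has weight $w$} if $\gamma b=\chi(\gamma)^wb$ for $\gamma\in\Gamma^{\cyc}$. A functional $\lambda$ \emph{has weight $w$} if $\lambda\circ\gamma=\chi(\gamma)^w\lambda$.

Let $\mathbb G_a^n$ act on $GL_{N,A}$ by left multiplication by $\exp(-\kappa_X(v'))$. It is a subgroup of the unipotent group $\mathbf N$ of the matrices $1+x$ with $x$ of negative degree. Since $\kappa_X$ is a split injection into the degree $-1$ part, this subgroup has a normal complement in $\mathbf N$. So the quotient $Q$ of $GL_{N,A}$ by $\mathbb G_a^n$ exists, is smooth, and is affine over $\mathbf N\backslash GL_{N,A}$. The latter scheme is quasi-affine. Hence there are invariant functions $\xi=(\xi_1,\dots,\xi_e)$ on $GL_{N,A}$, homogeneous for $\mathbb G_m$, which define an immersion of $Q$ into an affine space over $A$. Each $\xi_i(z)$ lies in $B^{\Gamma_U}$ and has a weight.

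\begin{prop}\label{weights}
There is a constant $w_0$ such that every nonzero continuous functional $B^{\Gamma_U}\to\Q_p$ of weight $w$ satisfies $|w|\le w_0$.
\end{prop}

\pf Take $a$ as in Lemma~\ref{koszul} for $\Gamma_U$. It suffices to show that the polynomials of degree at most $a$ in $\xi(z)$, with coefficients in $\bigcup_kB_k^{\Gamma_U}$, are dense in $B^{\Gamma_U}$. Indeed, the coefficients are fixed by open subgroups of $\Gamma^{\cyc}$, and the monomials have bounded weight.

Let $b\in(B^+)^{\Gamma_U}$ and fix $j$. For large $k$, Lemma~\ref{koszul} gives $\Phi\in B_k^+[\mathbf u]$ of degree at most $a$, invariant modulo $p^j$ under the translations (\ref{transl}) belonging to $\Gamma_U$, such that
$$p^cb\equiv\sum_\gamma\gamma(\Phi(u))\pmod{p^j}.$$
The sum is over representatives of $\Gamma_U/\Gamma_{U,k}$. Taking logarithms of the translations shows that the derivatives of $\Phi$ along these $J_i$ vanish modulo $p^{j-c}$.

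Let $J$ be the derivative of the action of $\mathbb G_a^n$. On the affine scheme $GL_{N,A}$ the map $d\xi$ has constant rank, and its kernel is the image of $J$. So $\operatorname{id}=J\pi+\varsigma\,d\xi$ for some matrices of regular functions $\pi$ and $\varsigma$. Their values at $z_k$ are bounded for large $k$. Taylor's formula gives
$$\Phi(u)\equiv\Phi\big(\varsigma(z_k)\,d\xi_{z_k}(u)\big)\equiv\Phi\big(\varsigma(z_k)\,p^{c-k}(\xi(z)-\xi(z_k))\big)\pmod{p^{j-c}} .$$
The last expression is a polynomial of degree at most $a$ in $\xi(z)$ with coefficients in $B_k$. The sum of its conjugates has coefficients in $B_k^{\Gamma_U}$. As $j$ is arbitrary, the density follows. \fin

\section{From homotopy classes to periods}

This section contains the proof of the main theorem. Transversality is used in \S\ref{dimsec} and the homotopy class $f$ in \S\ref{funsec}. The last paragraph is algebraic.

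\begin{thm}\label{main}
Let $X$ and $Y$ be projective of dimension $n$ over $K$. Let $\rho$ be a transverse local system on $X$, and let $f:Y_{\et}\to X_{\et}$ be a nondegenerate map over $K$. Then there are an algebraically closed field $\Omega\supset K(Y)$ and a point $x\in X(\Omega)$ which has the same local periods as the tautological point $y\in Y(\Omega)$.
\end{thm}

\subsection{The locus of large stabilizers}\label{dimsec}

By Raynaud's theory \cite{BL}, $X$ has a formal model $\mathfrak X$ with a finite affine cover whose generic fibres are charts. From now on $U$ runs through these charts. Let $\mathfrak X_\eta$ be the special fibre of $\mathfrak X\widehat\otimes\cO_L$. It is a noetherian scheme of dimension $n$ over the residue field $k(\eta)$ of $L$. Let $\operatorname{sp}:\widetilde X\to\mathfrak X_\eta$ be the specialization map.

\begin{prop}\label{dim}
For $1\le i\le n$, the points of the charts where the stabilizer of $z$ has dimension at least $i$ specialize into a closed subset $\Sigma_i\subset\mathfrak X_\eta$ of dimension at most $n-i$.
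\end{prop}

\pf These points form a closed subset, stable under generization. By compactness of the constructible topology, it suffices to treat one of them, of rank one. It has values in a complete algebraically closed field $\Omega\supset L$. Let $x\in X(\Omega)$ be its image, and let $\bar x$ be the specialization of $x$. We must prove that $\bar x$ has transcendence degree at most $n-i$ over $k(\eta)$.

Let $F\subset\Omega$ be the completed algebraic closure of $K(x)$, and put $\delta=\operatorname{tr.deg}(K(x)/K)$. Then $d(F)\le\delta$. Lift the point to the $G\times G$-torsor, so that $z=P_X^{-1}P_Y$ with $P_X$ defined over $F$. Since the types agree, $\n=z\,\n_\eta z^{-1}$ is a conjugate of $\n_x$. The Hodge--Tate flag at $\eta$ is determined by $P_X\n P_X^{-1}$, so $F(\n)$ contains $F_\eta$. By Lemma~\ref{eta}, $k(\eta)$ is algebraic over the residue field of $F_\eta$. It is therefore enough to prove
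$$d(F(\n))\le2n-i .$$

Suppose that (\ref{stab}) has a solution with $s=1$. The operator $\mu-\kappa_X(v')$ is diagonalizable, and the sum of its eigenspaces for the eigenvalues at most $b$ is $\bigoplus_{a\le b}H^a$. The same holds for $Y$. So $z$ preserves these flags, and $\n=\n_x$. Then $d(F(\n))=d(F)\le n$.

Otherwise all solutions have $s=0$. As $\kappa_Y$ is injective at $\eta$, the space $\kappa_X^{-1}(\n)$ has dimension at least $i$. The conjugates of $\n_x$ with this property form a variety $Z$ defined over $F$. The fibre of $\mathfrak S_X$ at $x$ has dimension at least $\dim Z+i$, so transversality gives $\delta+\dim Z+i\le2n$. Hence $d(F(\n))\le\delta+\dim Z\le2n-i$. \fin

For $q\ge1$ put $\mathcal F_{q,j}=(\bA_q/p^j)(n+1-q)$. Let $\widetilde U$ be the part of $\widetilde X$ above $U_L$.

\begin{cor}\label{localize}
For each $q$ there is a constant $c$ such that $p^c$ kills the kernel of
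$$H^{n+1}(\widetilde X,\mathcal F_{q,j})\longrightarrow\bigoplus_UH^{n+1}(\widetilde U,\mathcal F_{q,j}).$$
\end{cor}

\pf Let $\mathcal R^i=R^i\operatorname{sp}_*\mathcal F_{q,j}$, for $1\le i\le n$. Cover the complement of $\Sigma_i$ by finitely many principal open subsets of the affine pieces of $\mathfrak X_\eta$. Their inverse images are rational subsets $U'$, over which the stabilizers have dimension less than $i$. Above any rational subset of $U'$, the cohomology of $\mathcal F_{q,j}$ is almost the cohomology of $\Gamma$ with values in a successive extension of $q$ discrete semilinear $B^+/p^j$-modules. By Proposition~\ref{vanish}, $p^c\mathcal R^i$ is supported on $\Sigma_i$.

Grothendieck's vanishing theorem now shows that $p^c$ kills $H^{n+1-i}(\mathfrak X_\eta,\mathcal R^i)$, and that $H^{n+1}(\mathfrak X_\eta,\mathcal R^0)=0$. We conclude by the Leray spectral sequence. \fin

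\subsection{An invariant functional}\label{funsec}

Let $L_\infty$ be the toric tower over $L$, which is a $\Gamma_S$-torsor. For a $p$-complete $\Gamma_S$-module $\mathcal M$, the group $H^{n+1}(\Gamma_S,\mathcal M(n))$ is the module of coinvariants. Multiply $t^{q-1}$ by a power of $p$ so that it lies in $\bA_q(L_\infty)$. It then defines classes
$$o_{q,j}\in H^{n+1}(\Gamma_S,(\bA_q(L_\infty)/p^j)(n+1-q)).$$
We say that a family of classes indexed by $j$ is \emph{large} if their orders are at least $p^{j-c}$, with $c$ independent of $j$.

\begin{lem}\label{large}
For each $q$, the images of the $o_{q,j}$ in $H^{n+1}(\widetilde X,\mathcal F_{q,j})$ are large.
\end{lem}

\pf We first show that the $o_{q,j}$ are large. It suffices to find a continuous functional $\lambda_0$ on $\bB_q(L_\infty)$ with $\lambda_0(t^{q-1})\neq0$ and $\lambda_0\circ\gamma=\chi(\gamma)^{q-1}\lambda_0$ for all $\gamma\in\Gamma_S$. Taking a trace, we may assume $L=L_0$. Embed $L_0$ by $T\mapsto[T^\flat]$. Then $\bB_q(L_\infty)$ is the completed direct sum of the spaces
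$$(\bB_q(\widehat K_\infty)\widehat\otimes_KL_0)\,[T^\flat]^\alpha,\qquad\alpha\in(\Z[1/p]\cap[0,1))^n .$$
Project to the component $\alpha=0$, and apply the constant term $L_0\to K$ of the iterated Laurent expansion. The constant term kills the images of the $T_i\partial/\partial T_i$, so the resulting map is invariant under $\Z_p(1)^n$. By \cite[\S 3]{Ta}, the operator $\gamma_0-\chi(\gamma_0)^{q-1}$ is bijective on $\widehat K_\infty(i)$ for $i\neq q-1$, and has cokernel $K$ for $i=q-1$. So its image in $\bB_q(\widehat K_\infty)$ is closed and does not contain $t^{q-1}$. This gives $\lambda_0$.

Let $\mathcal M$ be the discrete $G_L$-module of sections of $\mathcal F_{q,j}$ over the completed algebraic closure of $L$. Almost zero modules over $\bA_q/p^j$ are killed by $p^q$. So the classes stay large in $H^{n+1}(G_L,\mathcal M)$, by almost purity.

By the fibre sequence of \cite{HHW} and invariance under extension of algebraically closed fields, $(X_L)_{\et}$ is the fibre product $X_{\et}\times_{BG_K}BG_L$. The composite $BG_L\to Y_{\et}\to X_{\et}$ therefore gives a section of $(X_L)_{\et}\to BG_L$. Along this section the two $G$-torsors of \S\ref{charts} are identified, so the section lifts to each $X_m$. Hence $H^*(G_L,\mathcal M)\to H^*(X_m,\mathcal M)$ is injective. By Theorem~\ref{scholze}(1), d\'evissage and the Hochschild--Serre spectral sequence, $H^*(X_m,\mathcal M)\to H^*(X_m,\mathcal F_{q,j})$ is an almost isomorphism. We pass to the limit over $m$. \fin

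For a chart $U$, let $B$ be the ring of \S\ref{charts} with $U'=U_L$, and put $R_q=\bB_q(B)^{\Gamma_U}$. This is a Banach algebra with an action of $\Gamma_S$. Since $H^1(\Gamma_U,B)=0$, we have
\begin{equation}\label{graded}
t^iR_q/t^{i+1}R_q\simeq B^{\Gamma_U}(i)\qquad(0\le i<q).
\end{equation}

\begin{prop}\label{functional}
There is a chart $U$ such that, for infinitely many $q$, there is a continuous functional $\lambda:R_q\to\Q_p$ with $\lambda(t^{q-1})\neq0$ and $\lambda\circ\gamma=\chi(\gamma)^{q-1}\lambda$ for all $\gamma\in\Gamma_S$.
\end{prop}

\pf Fix $q$. By Lemma~\ref{large} and Corollary~\ref{localize}, there is a chart $U$ on which $o_{q,j}$ has order at least $p^{j-c}$ for infinitely many $j$. Put $R_q^+=\bA_q(B)^{\Gamma_U}$. The pullback to $\widetilde U$ factors through the coinvariants of $(R_q^+/p^j)(1-q)$. As $\Z/p^j$ is self-injective, we obtain invariant maps $R_q^+(1-q)\to\Z/p^j$ whose value on our multiple of $t^{q-1}$ has valuation at most $c$. By compactness they have a limit point $R_q^+(1-q)\to\Z_p$, which gives $\lambda$. There are finitely many charts, so one of them occurs for infinitely many $q$. \fin

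\subsection{A point with values in a differential field}\label{diffsec}

We fix $U$ as in Proposition~\ref{functional}, and $w_0$ as in Proposition~\ref{weights}. It is essential that $w_0$ does not depend on $q$. Fix for the moment one of the integers $q$, with its functional $\lambda$. Let $I$ be the largest ideal of $R_q$ contained in $\ker\lambda$, and put $\overline R_q=R_q/I$. The group $\Gamma_S$ acts on $\overline R_q$, and $t^{q-1}\neq0$ in this ring.

\begin{lem}\label{nil}
\begin{enumerate}
\item A nonzero element of $\overline R_q$ of weight $w$ satisfies $-w_0\le w\le q-1+w_0$.
\item If the image of $b\in R_q$ in $R_q/t$ has weight $w\neq0$, then $b$ is nilpotent in $\overline R_q$.
\end{enumerate}
\end{lem}

\pf (1) Let $b$ be such an element, and let $i$ be the largest integer with $\lambda(bt^iR_q)\neq0$. By (\ref{graded}), $x\mapsto\lambda(bt^ix)$ is a nonzero continuous functional on $B^{\Gamma_U}$, of weight $q-1-w-i$. As $0\le i\le q-1$, Proposition~\ref{weights} gives the result.

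(2) We prove by descending induction on $i\le q$ that $b^et^i=0$ in $\overline R_q$ for some $e$. Suppose $b^et^{i+1}=0$. We have $\gamma b\in\chi(\gamma)^wb+tR_q$. So for $e'\ge e+q$, the binomial formula shows that $b^{e'}t^i$ has weight $e'w+i$ in $\overline R_q$. By (1) it vanishes for large $e'$. \fin

We shall use the following remark. If a polynomial $b(W)$ with coefficients in a $\Q_p[\Gamma_S]$-module is invariant under $\Z_p(1)^n$, then its values at the points of $\Z_p^n$ are the conjugates of $b(0)$. Hence
\begin{equation}\label{const}
b(0)=0\quad\text{implies}\quad b=0 .
\end{equation}

Since $H^1(\Gamma_U,\bB_q(B))=0$, we can translate $W'$ by an element of $\bB_q(B)^n$ so that it becomes $\Gamma_U$-invariant. Call the new variables $W''$. The ring of $\Gamma_U$-invariants of $\bB_q(B)[W,W']$ is then $R_q[W,W'']$. It contains $A$ and the entries of $\tilde g$, and $\Gamma_S$ acts on it.

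\begin{lem}\label{slice}
There is a $\Gamma_S$-equivariant map of $R_q[W]$-algebras $\sigma:R_q[W,W'']\to\overline R_q[W]$.
\end{lem}

\pf Let $\Lambda$ be the quotient of $\overline R_q[W]$ by its nilradical. Then $t=0$ in $\Lambda$. By (\ref{modt}), the map $W''\mapsto\tilde g$ identifies the affine space over $\Lambda$ with the fibre of $GL_{N,A}\to Q$ above a point $\bar g\in Q(\Lambda)$.

If $\xi_i$ has nonzero weight, then $\xi_i(z)$ vanishes in $\Lambda$ by Lemma~\ref{nil}(2), and so $\xi_i(\bar g)=0$ by (\ref{const}). Thus $\bar g$ is fixed by $\mathbb G_m$. Its fibre is a $\mathbb G_m$-equivariant torsor under $\mathbb G_a^n$, and $\mathbb G_m$ acts on $\mathbb G_a^n$ with nonzero weight. Such a torsor has a unique fixed section. So there is a unique $W''_*\in\Lambda^n$ at which $\tilde g$ preserves the gradings.

Let $\tilde g_0$ and $\tilde g_{-1}$ be the components of $\tilde g$ of degree $0$ and $-1$. Choose an $\cO(U)$-linear retraction $\operatorname{pr}$ of $\kappa_X$, and consider the $n$ equations in $W''$
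$$\operatorname{pr}\big(\tilde g_{-1}\cdot\operatorname{adj}(\tilde g_0)\big)=0,$$
where $\operatorname{adj}$ is the adjugate matrix. The point $W''_*$ is a solution. By (\ref{modt}), the Jacobian matrix at this point is $-\det(\tilde g_0)\cdot\operatorname{id}$, which is invertible. By Hensel's lemma $W''_*$ lifts uniquely to a solution in $\overline R_q[W]$, and this defines $\sigma$. By (\ref{equiv}), both the equations and the condition defining $W''_*$ are stable under $\Gamma_S$. Uniqueness gives the equivariance. \fin

\noindent\textit{Proof of Theorem~\ref{main}:} Let $a_\beta<a_\alpha$. By (\ref{equiv}), the polynomial $\sigma(\tilde g_{\beta\alpha})$ is invariant under $\Z_p(1)^n$, and its constant term has negative weight. Lemma~\ref{nil}(1) and (\ref{const}) give
\begin{equation}\label{key}
\sigma(\tilde g_{\beta\alpha})^{w_0+1}=0\qquad(a_\beta<a_\alpha).
\end{equation}

Now let $q$ vary, and form the ring
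$$\mathcal D=\Big(\prod_q\overline R_q[W]\Big)[1/t].$$
It is nonzero, because $t^{q-1}\neq0$ in $\overline R_q$. It carries the commuting derivations $\partial_i=t^{-1}\partial/\partial W_i$. A minimal prime of a $\Q$-algebra is stable under derivations. Choose one in $\mathcal D$, and let $F$ be its residue field. It is a differential field.

The maps $\sigma$ give homomorphisms $\cO(S)\to F$ and $\cO(U)\to F$. The first takes $T_i\partial/\partial T_i$ to $\partial_i$. The ring of an affine open subset of $Y$ on which $T$ is \'etale has no nonzero proper differential ideal, so $F$ is a differential extension of $K(Y)$. The second homomorphism gives a point $x\in X(F)$.

The invertible matrix $g=(t^{a_\alpha-a_\beta}\sigma(\tilde g_{\beta\alpha}))$ defines an isomorphism $E_Y\otimes F\simeq x^*E_X$. It is horizontal, by (\ref{horiz}) and the chain rule. By (\ref{key}), whose exponent does not depend on $q$, it preserves the filtrations. The types agree, so it is an isomorphism of filtered spaces.

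Finally, apply the Taylor homomorphism
$$F\to F[[s_1,\dots,s_n]],\qquad b\mapsto\sum_\alpha\partial^\alpha(b)\,s^\alpha/\alpha! .$$
Its restriction to $K(Y)$ identifies $F[[s]]$ with the completed local ring of $Y_F$ at $y$. It turns $x$ into a map $\psi$ from the completion of $Y_F$ at $y$ to the completion of $X_F$ at $x$. It turns $g$ into an isomorphism of filtered connections $E_Y\simeq\psi^*E_X$. Since $\kappa_Y$ is injective at $y$, the differential of $\psi$ is injective, and $\psi$ is an isomorphism. We take for $\Omega$ an algebraic closure of $F$. \fin

\noindent\textit{Remark:} If $x$ is defined over a finite extension of $K(Y)$, then $\psi$ is the completion of the correspondence defined by $x$. In particular this correspondence dominates $X$. We may also replace $F$ by the differential field generated over $K(Y)$ by $x$ and $g$, so that $\Omega$ is abstractly isomorphic to $\C$.

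\section{Applications}

We first construct morphisms from homotopy classes. We then show that homotopy equivalences are nondegenerate, and we check the hypotheses for subvarieties of Shimura varieties.

\subsection{Morphisms}

\begin{thm}\label{hom}
In the situation of Theorem~\ref{main}, suppose that periods separate the points of $X$. Then there is a unique surjective morphism $\varphi:Y\to X$ such that $\varphi^*E_X$ and $E_Y$ are isomorphic on the formal completion at a geometric generic point. The line bundles $\varphi^*\omega_X$ and $\omega_Y$ are numerically equivalent. If $f$ is induced by a morphism, this morphism is $\varphi$.
\end{thm}

\pf The point $x$ of Theorem~\ref{main} is unique, so it is fixed by $\operatorname{Aut}(\Omega/K(Y))$. It defines a rational map $\varphi$, which is dominant by the preceding remark. A local system on $\mathbb P^1$ is geometrically constant, so its Kodaira--Spencer map is zero. Hence $X$ contains no rational curve, and $\varphi$ is a morphism. Uniqueness is clear. If $f$ is induced by a morphism, the latter is generically \'etale by Lemma~\ref{bott}, and it sends $y$ to a point with the same local periods. So it equals $\varphi$.

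Identify $\Omega$ with $\C$. The formal horizontal isomorphism $E_Y\simeq\varphi^*E_X$ converges. It extends to the universal cover of $Y(\C)$, where it still preserves the filtrations. Two of its determinations differ by a horizontal filtered automorphism. Such an automorphism acts on $\omega_Y$ by an eigenvalue of a horizontal endomorphism of $E_Y(V_\omega)$, hence by a constant. So $\omega_Y\otimes\varphi^*\omega_X^{-1}$ is flat. \fin

\subsection{Homotopy equivalences}

In this paragraph $\bG$ is adjoint and $V=\operatorname{Lie}\bG$. We write $K_X$ for the canonical bundle.

\begin{prop}\label{nondeg}
Let $X$ be projective of dimension $n$, and let $\rho$ be a local system on $X$ with Zariski dense geometric monodromy. Then $\rho$ is de Rham. Suppose that $\chi(X,K_X)\neq0$ and $(\omega_X^n)\neq0$. If $Y$ is smooth and projective, every equivalence $f:Y_{\et}\to X_{\et}$ over $K$ is nondegenerate, and $(\omega_Y^n)=(\omega_X^n)$.
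\end{prop}

\pf The local system $f^*\rho$ also has dense geometric monodromy. A simple factor $V_i$ of $V\otimes\overline\Q_p$ is geometrically irreducible, so $\operatorname{End}V_i$ is de Rham by Theorem~\ref{petrov}. The adjoint action embeds $V_i$ in $\operatorname{End}V_i$. Hence $\rho$ and $f^*\rho$ are de Rham.

For every representation $V'$, the map $f$ identifies the Galois modules $H^*(X_{\overline K},V')$ and $H^*(Y_{\overline K},V')$. In particular $\dim Y=n$. Let $a$ be the last jump of the filtration of $E_X(V')$. By Theorem~\ref{scholze}(2), the number
$$\sum_i(-1)^i\dim\operatorname{gr}^bD_{dR}H^i(X_{\overline K},V')$$
is zero for $b>a+n$, and equals $(-1)^n\chi(X,K_X\otimes F^aE_X(V'))$ for $b=a+n$. The same holds on $Y$. The trivial representation gives $\chi(Y,K_Y)=\chi(X,K_X)\neq0$.

For $\operatorname{Sym}^eV'$ the last jump is $ea$. The number $\chi(K_X\otimes\operatorname{Sym}^eF^a)$ is a polynomial in $e\ge0$, and it is nonzero at $e=0$. So for large $e$ the largest index $b$ giving a nonzero sum is $ea+n$. Therefore $a$ is the same for $X$ and for $Y$. After extending $K$ and the coefficients, this applies to every irreducible representation of $\bG_{\overline\Q_p}$. A dominant cocharacter is determined by its pairings with the dominant weights, so the types agree.

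Taking $V'=V_\omega$ now gives $\chi(K_X\otimes\omega_X^e)=\chi(K_Y\otimes\omega_Y^e)$ for all $e\ge0$. Hence $(\omega_Y^n)=(\omega_X^n)$. \fin

\begin{thm}\label{isom}
Let $X$ and $\rho$ satisfy the hypotheses of Proposition~\ref{nondeg}. Suppose that $\rho$ is transverse and that periods separate the points of $X$. Then every smooth projective variety $Y$ with $Y_{\et}\simeq X_{\et}$ over $K$ is isomorphic to $X$.
\end{thm}

\pf Theorem~\ref{hom} gives $\varphi:Y\to X$ with $(\omega_Y^n)=\deg\varphi\cdot(\omega_X^n)$. By Proposition~\ref{nondeg}, $\varphi$ is birational. The second Betti numbers agree, so $\varphi$ has no exceptional divisor. As $X$ is smooth, $\varphi$ is an isomorphism. \fin

\subsection{Subvarieties of Shimura varieties}

Let $M$ be a connected Shimura variety of neat level over a number field $k_0\subset\C$, attached to a $\Q$-simple adjoint group. Write $M(\C)=\Pi\backslash D$. For each $p$, let $\bG$ be the corresponding group over $\Q_p$, and put $V=\operatorname{Lie}\bG$. The tower of $p$-power levels gives a local system $\rho$ on $M$. Its geometric monodromy is Zariski dense, by Borel's density theorem.

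For every $p$-adic field $K\supset k_0$, the local system $\rho$ is de Rham on $M_K$ \cite[Thm.~1.2]{LZ}. After extension of scalars to $\C$, the functor $V'\mapsto E(V')$ is the usual variation of Hodge structure \cite[Thm.~1.5]{DLLZ}. So $\kappa$ is an isomorphism from $T_xM$ onto $\n_x$, and $\omega$ is ample on projective subvarieties. Moreover, transversality and the separation of points do not depend on $p$.

A smooth projective subvariety $X\subset M$ is K\"ahler hyperbolic, so $\chi(X,K_X)>0$ by Gromov's theorem \cite{Gr}. Thus Proposition~\ref{nondeg} applies to $X$ as soon as its geometric monodromy is dense.

\begin{lem}\label{examples}
The local system $\rho$ is transverse on $M$, and on general complete intersections in $M$. If $D$ is a ball, it is transverse on every smooth subvariety of $M$.
\end{lem}

\pf The conjugates of $\n_x$ form a flag variety of dimension $\dim M$, on which the normalizer of $\n_x$ has finitely many orbits. The Killing form identifies $\n_x\cap\n$ with the conormal space at $\n$ of its orbit. So the fibres of $\mathfrak S_M\to M$ have dimension $\dim M$.

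For $v\neq0$, passing through $x$ and being tangent to $v$ are two independent linear conditions on a hypersurface. So a general hypersurface section lowers $\dim\mathfrak S$ by at least two.

If $D$ is a ball, the nonzero elements of $\n$ are matrices of rank one. Their common image, or their common kernel, determines $\n$. So $\n=\n_x$ for every triple in $\mathfrak S$. \fin

\begin{lem}\label{separate}
Let $1\le n<\dim M$. If the degrees are large enough, periods separate the points of a general $n$-dimensional complete intersection in $M$.
\end{lem}

\pf At each point $x$, the period map embeds the formal completion of $M$ in a flag variety of $V$. This embedding is well defined up to $GL_N$. Let $\mathcal J_b(x)$ be the variety of $b$-jets at $x$ of smooth $n$-dimensional subvarieties of $M$. Its dimension $\nu_b$ tends to infinity with $b$. Choose $b$ such that $\nu_b>N^2+2\dim M$.

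If two points $x\neq x'$ of a smooth subvariety have the same local periods, then its jets at $x$ and $x'$ have period images which are conjugate under $GL_N$. This is a constructible condition. Given $x$, $x'$ and the first jet, the second one lies in a set of dimension at most $N^2$. Forms of degree at least $2b+1$ have arbitrary $b$-jets at two distinct points. So, for fixed $(x,x')$, the complete intersections with conjugate jets have codimension at least $\nu_b-N^2$. The pairs $(x,x')$ depend on $2\dim M$ parameters, and the lemma follows. \fin

\begin{thm}\label{shimura}
Let $2\le n<\dim M$. If $M$ is not compact, assume that $n$ is smaller than the codimension of the Baily--Borel boundary. For every multidegree with large enough entries, there is a dense Zariski open set $\mathcal U$ of $n$-dimensional complete intersections with the following property. Let $k\supset k_0$ be a field which embeds in a finite extension of some $\Q_p$. Let $X\in\mathcal U(k)$, and let $Y$ be smooth and projective over $k$. If $Y_{\et}\simeq X_{\et}$ over $k$, then $Y\simeq X$ over $k$.
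\end{thm}

Finitely generated fields of characteristic zero embed in $p$-adic fields, so this contains Theorem~\ref{A}.

\medskip
\pf We choose $\mathcal U$ so that its members are smooth, avoid the boundary, satisfy the conclusions of Lemmas~\ref{examples} and~\ref{separate}, and have fundamental group $\Pi$. The last condition is the Lefschetz theorem for quasi-projective varieties \cite{GM}. Embed $k$ in a $p$-adic field $K$. Theorem~\ref{isom} gives $Y_K\simeq X_K$. To descend this isomorphism to $k$, it suffices to show that $X_\C$ has no nontrivial automorphism.

An automorphism $\alpha$ of $X_\C$ induces an automorphism of $\Pi$, up to conjugation. Since $\Pi$ is irreducible and $\dim M\ge3$, strong rigidity \cite{Ma} extends it to the Lie algebra of $\operatorname{Aut}D$. It therefore extends to the $\Q$-algebra spanned by $\Pi$ in the adjoint representation. This algebra is simple, and its simple complex modules are the simple factors $V_i$ of $V_\C$. So $\alpha^*$ permutes the irreducible local systems $V_i$. A polarizable complex variation of Hodge structure on an irreducible local system is unique up to a shift \cite{De}. The Hodge numbers of each $V_i$ are symmetric about zero, so the shifts vanish, and $\alpha^*E_X\simeq E_X$. Thus $x$ and $\alpha(x)$ have the same local periods, and $\alpha$ is the identity. \fin

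Without the separation of points, we still recover the variety up to a finite correspondence.

\begin{cor}
Let $X\subsetneq M_K$ be a smooth projective subvariety on which $\rho$ is transverse and has dense geometric monodromy. (Transversality is automatic if $D$ is a ball.) Let $Y$ be smooth and projective, with $Y_{\et}\simeq X_{\et}$ over $K$. Then there is an irreducible subvariety $Z\subset Y\times X$, generically finite and dominant over both factors, on which the pullbacks of $E_Y$ and $E_X$ are formally isomorphic at a geometric generic point.
\end{cor}

\pf By Proposition~\ref{nondeg}, Theorem~\ref{main} applies. By the remark at the end of \S\ref{diffsec}, it suffices to show that only finitely many $x\in X(\Omega)$ have the same local periods as $y$. Identify $\Omega$ with $\C$ over $k_0$.

Consider the pairs $(x,g)$, where $g:E_{Y,y}\simeq E_{X,x}$ identifies the formal images of the period maps. This is a closed condition at each finite order, so these pairs form an algebraic set. If its image in $X$ is infinite, it contains an analytic arc along which $x$ moves. Let $D_X\subset D$ be a component of the inverse image of $X(\C)$. Differentiating along the arc gives an element of $\mathfrak{gl}(V_\C)$ whose vector field is tangent to $D_X$ and is not zero on it.

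The monodromy is dense, so the Zariski closure of $D_X$ is the compact dual $\check D$. The vector fields on $\check D$ which are tangent to $D_X$ therefore form a nonzero ideal of $\operatorname{Lie}\operatorname{Aut}\check D$. So $D_X$ contains a slice $D_1\times\{*\}$, for an irreducible factor $D_1$ of $D$. The lattice $\Pi$ is irreducible, so this slice has dense image in $M(\C)$. This contradicts $X\neq M$. \fin

\subsection{Limits of the method}

We end by saying what is not proved here. The inequality $\dim\mathfrak S_X\le2\dim X$ is used only in Proposition~\ref{dim}. I do not know whether the injectivity of $\kappa$ is enough for Theorem~\ref{main}.

Theorem~\ref{hom} gives a retraction and not a bijection: we do not show that $f$ is homotopic to $\varphi_{\et}$. It concerns points of $X$ over fields of transcendence degree $\dim X$, and it says nothing about the section conjecture for $K$-points.

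Finally, Lemma~\ref{large} uses cohomology with torsion coefficients, uniformly along the tower. This is where the boundedness of $\lambda$ comes from. The proof therefore needs the profinite homotopy type, and it leaves open whether the schematization over $\Q_p$ of \cite[\S 3.5.3]{To} already determines $X$.

\end{document}
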